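# Almost sure Lyapunov instability of Diophantine invariant tori in three degrees of freedom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study real-analytic Hamiltonians with three degrees of freedom near an invariant Lagrangian torus. For almost every frequency we prove that, if the Fourier–Taylor coefficients are chosen independently at random around those of any given Hamiltonian, then the torus is Lyapunov unstable with probability one. No convexity is assumed. Orbits escape along an infinite chain of normally hyperbolic cylinders accumulating on the torus. The chain is chosen arithmetically so that each double resonance where it is interrupted is governed by a separatrix map with one harmonic. Drift along the cylinders is obtained without estimating the splitting of separatrices.

## 1 The main result

Consider the real-analytic Hamiltonian
$$H(\theta,I)=\omega\cdot I+F(\theta,I),\qquad F=\sum_{k\in\mathbb Z^3}\ \sum_{|\alpha|\ge2}F_{k\alpha}\,e^{ik\cdot\theta}I^\alpha, \tag{1.1}$$
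where $\theta\in\mathbb T^3$ and $I\in\mathbb R^3$. The torus $\mathcal T=\{I=0\}$ is invariant and has frequency $\omega$. Every analytic KAM torus can be put in this form. We call $\mathcal T$ *Lyapunov unstable* if it has a neighborhood that is left by forward orbits starting arbitrarily close to $\mathcal T$.

### 1.1 Stability and instability of invariant tori

In two degrees of freedom, KAM tori divide the energy levels and a typical torus is stable. In higher dimension a typical Diophantine torus is still stable for doubly exponentially long times [MG, BFN].

Arnold [Ar1] discovered a mechanism that can destroy stability in the long run, and Chirikov [Ch] described it through the separatrix map. Kaloshin, J. Zhang and K. Zhang [KZZ] used this map to study diffusion along one cylinder, away from further resonances and for a special open class of perturbations.

Drift along *finitely many* resonances is now known to be generic. See [BKZ, KZ] for smooth convex systems, and the recent preprint of Gulkanov [Gu] for a residual set of analytic systems without convexity.

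To leave a torus an orbit must use *infinitely many* resonances of one Hamiltonian, whose strengths tend to zero very fast. Unstable tori were constructed by Douady [Do] in the smooth category and by Farré and Fayad [FF] in the analytic one. Orbits accumulating on KAM tori of smooth convex systems are constructed in [GK, ZC]. Fayad, Paradela, Saprykina and Seara [FPSS] proved that, in five or more degrees of freedom, generic *integrable* analytic Hamiltonians can be approximated by ones with an unstable torus. These results all choose the perturbation to suit the orbit.

### 1.2 The conjecture on typical instability

Arnold conjectured that, from three degrees of freedom on, instability is the rule rather than the exception (see [Ar2] and the discussion in [FPSS]). For tori this reads as follows.

**Conjecture.** *A Diophantine invariant torus of a typical analytic Hamiltonian with at least three degrees of freedom is Lyapunov unstable.*

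We prove it in three degrees of freedom, with "typical" understood in the sense of measure.

### 1.3 Statement of the Main Result

For $\varsigma>0$ let $\mathcal B_\varsigma$ be the Banach space of real series $F$ as in (1.1) with
$$\|F\|=\sup|F_{k\alpha}|e^{\varsigma|k|}<\infty,$$
where $|k|$ is the Euclidean norm. After rescaling $I$, every analytic $F$ belongs to one of these spaces.

Fix $F^0\in\mathcal B_\varsigma$ and $\lambda>0$. Let $\mathbf P$ be the measure under which the real and imaginary parts of $e^{\varsigma|k|}(F_{k\alpha}-F^0_{k\alpha})$ are uniform on $[-\lambda,\lambda]$, and independent apart from the reality condition.

Almost every $\omega$ has the following property: for each $\epsilon>0$ there is $c>0$ such that
$$|k\cdot\omega|\ge c|k|^{-2-\epsilon}\qquad\text{for all }k\in\mathbb Z^3\setminus\{0\}. \tag{1.2}$$

**Theorem 1.1.** *Let $\omega$ satisfy (1.2). For every $\varsigma,\lambda>0$, every $F^0\in\mathcal B_\varsigma$ and $\mathbf P$-almost every $F$, the torus $\mathcal T$ is Lyapunov unstable for (1.1). The escaping orbits can be taken in the level $\{H=0\}$.*

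In particular, instability is dense in $\mathcal B_\varsigma$.

The proof has three steps.

1. **(A ladder of resonances)** We join $\omega$ to the outside by arcs on each of which one harmonic dominates all others. The arcs meet only at double resonances of a special kind.
2. **(Cylinders and the separatrix map)** Almost surely the arcs carry normally hyperbolic cylinders, and these are connected at the double resonances.
3. **(Drift)** An obstruction to drift along a cylinder would produce two homoclinic orbits with the same ends and the same action. This has probability zero.

### 1.4 Possible extensions of Theorem 1.1

- **(More degrees of freedom)** Step 3 uses that the cylinders have two-dimensional sections.
- **(Elliptic equilibria)** Step 1 uses that harmonics decay according to a Euclidean norm. Near an equilibrium the relevant norm is polygonal.
- **(Baire genericity)** Step 2 uses lower bounds on all scales, which hold almost surely but not on an open set.

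We make no claim in these three cases.

### 1.5 Remarks on Theorem 1.1

The *torsion* is the quadratic form $B$ such that $\frac12B(I,I)$ is the average of the quadratic part of $F$. Its restriction to $\omega^\perp$ may be indefinite. Then variational methods do not apply, and the resonances have folds at which normal hyperbolicity is lost.

Several ideas come from earlier work. Reducing drift to the absence of a common invariant curve goes back to Moeckel [Mo]; see also [CY, GM]. Combining recurrence with the inclination lemma is taken from [GLS]. Testing transversality with smooth perturbations and then approximating by analytic ones appears in [GT, Gu]. Overdetermined systems, and a Diophantine condition at folds of another kind, are also used in [Gu].

Section 2 constructs the ladder. Sections 3 and 4 construct the cylinders. Section 5 proves drift and concludes. The classical results that we quote are stated in Appendix A.

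**Notation.** We take $\varsigma=1$; the general case differs only in notation. The letter $s$ denotes a small negative power of $2$, and $K=s^{-1/3}$. Asymptotic notation refers to $s\to0$ and is uniform in the coefficients of high order in $I$.

- $X\preceq Y$ means $|X|\le e^{K^{1-c}}|Y|$ for some fixed $c>0$. We write $O_*(Y)$ for such an $X$.
- A quantity is *tiny* if it is at most $\exp(-K^{1-o(1)})$.
- It is *moderate* if it is at most $\exp(O(K^2))$.
- It is *negligible* if it is at most $\exp(-cK^3)$.

The integer $\ell$ is a large fixed order of smoothness.

## 2 A ladder of resonances

### 2.1 Edges and links

We regard frequencies as points of the projective plane and put $\ell_k=\{\nu:k\cdot\nu=0\}$. By (1.2), if $\ell_k$ passes within $10s$ of $\omega$, then $|k|\ge K_-=K^{1-o(1)}$. Put $\Delta=K_-/100$.

The norm $\max(|k|/K,K^2|k\cdot\omega|)$ has a unit ball of volume of order one, and its first minimum on $\mathbb Z^3$ is at least $K^{-o(1)}$. By Minkowski's second theorem all its minima are $K^{o(1)}$. This has two consequences in the disc of radius $10s$ about $\omega$.

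- Only $K^{o(1)}$ lines $\ell_k$ with $|k|\le K^{1+o(1)}$ meet the disc.
- Every line meeting the disc is $o(s)$-close there to some $\ell_k$ with $|k|=K^{1+o(1)}$.

Let $k$ be primitive. A point of $\ell_k$ is *dominant* if every $n\notin\mathbb Zk$ resonant there satisfies $|n|>|k|+\Delta$. An *edge* is a maximal arc of dominant points.

For a rational point $Q$ let $\mathcal L_Q=\mathbb Z^3\cap Q^\perp$. Given a basis $(m,k)$ of $\mathcal L_Q$, let $N_0\le N_1$ be the two smallest of the numbers $|k+jm|$, $j\in\mathbb Z$. They are attained at consecutive $j$. We call $(m,k)$ a *link* if the lines spanned by $m$ and $k$ make an angle of at least $40^\circ$ and
$$2N_1+|m|\le3N_0-\frac{|k|}{100},\qquad |k|+|m|\le2N_0-\frac{|k|}{100}. \tag{2.1}$$
Then $Q$ is dominant for $m$. We say that the edge of $m$ through $Q$ is *linked* to each of the two edges of $k$ that end at $Q$.

**Proposition 2.1.** *There are points $\nu_s$ such that, for all small $s$, the points $\nu_s$ and $\nu_{s/2}$ are joined by a chain of $K^{o(1)}$ arcs of edges, each linked to the next. The arcs lie at distance of order $s$ from $\omega$, and all vectors involved have norm $K^{1+o(1)}$.*

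*Proof.* Take a zigzag converging to $\omega$ and invariant under the homothety of ratio $1/2$. Approximate its sides by resonant lines as above. On each scale the resulting polygon has $K^{o(1)}$ vertices and non-dominant points, and all of them are rational. Choose $\nu_s$ on the polygon at distance at least $K^{-4}$ from them. It remains to go around each such point $P$.

Represent $P$ by a primitive integer vector. The lattice $\mathcal L_P$ has covolume $|P|\ge K^{2-o(1)}$ and covering radius $R=K^{1+o(1)}$. Write nearby frequencies as $P+x$ with $x\in P^\perp$.

The *ray* of a primitive $a\in\mathcal L_P$ is $\{x=ta^\perp,\ t>0\}$, where $\perp$ is the quarter turn in $P^\perp$. We call two rays *joined* if their first edges are connected by a chain.

If $k\cdot P=-q<0$ and $h_a(k):=k\cdot a^\perp/|a|>0$, then $\ell_k$ meets the ray of $a$ at
$$|x|=q/h_a(k)\ge 1/|k|. \tag{2.2}$$
If $q=1$, then $(a,k)$ is a basis of the lattice of the intersection point. The vectors with $q=1$ project to a coset of $\mathcal L_P$.

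Choose $L=K^{o(1)}$ tending to infinity so fast that $1/(LR|P|)=o(s)$. Let $(a,b)$ be a basis of $\mathcal L_P$ with $a\cdot b>0$, $|a|\le|b|$ and $|b|\ge LR$. Since $|P|\le CR|a|$, the angle between $a$ and $b$ is $O(1/L)$. We join their rays. All constructions take place within $o(s)$ of $P$.

*Case 1: $|b|\le2|a|$.* Choose $k$ with $q=1$ and $k=1.35\,b^\perp-\frac12b+O(R)$. We measure lengths in units of $|b|$, up to $o(1)$, so that $|k|<1.44$.

By (2.2), both rays are dominant until they meet $\ell_k$. A ray $n$ strictly between them has $|n|\ge1.5$. Then all vectors $in+jk$ with $i\ne0$ have norm at least $1.5$. So $\ell_k$ is dominant between the two rays. For both $(a,k)$ and $(b,k)$ we have $1.35\le N_0\le N_1<1.44$, so (2.1) holds.

*Case 2: $|b|\ge L|a|$.* Let $Q$ be the first point on the ray of $b$ that lies on a line $\ell_k\not\ni P$ with $|k|\le|b|+|a|/2$. Some $k'$ with $q=1$ has $|k'|\le|b|$ and $h_b(k')\ge|b|-3R$. Hence $k$ has $q=1$ and $k=b^\perp+o(|b|)$.

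The ray of $b$ is dominant before $Q$. Rays between $a$ and $b$ have norm at least $|b|+0.9|a|$, so $\ell_k$ is dominant between the two rays. The pair $(a,k)$ is a link, because $N_0,N_1=(1+o(1))|k|$.

We now cut the corner at $Q$. Put
$$X=\pm\frac{k\cdot\nu}{a\cdot\nu},\qquad Y=-\frac{b\cdot\nu}{a\cdot\nu},$$
with the sign chosen so that the two edges just found are the positive coordinate half-axes. Resonant lines are $iX+jY+l=0$ with integer coefficients. If such a line meets the segment $\{X+Y=\frac12,\ X,Y\ge0\}$, its vector has norm $(1+o(1))|b|\sqrt{i^2+j^2}$.

The segment itself has $(i,j)=(2,2)$. A line with $i^2+j^2\le8$ crosses its interior only if an integer lies strictly between $i/2$ and $j/2$. Up to sign and multiples, this leaves $(2,-1)$, $(1,-1)$ and $(1,-2)$. Up to the symmetry $X\leftrightarrow Y$, the points to examine are the following.

| point | $m$ | $\lvert m\rvert$ | $N_0$ | $N_1$ |
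|---|---|---|---|---|
| $(0,\frac12)$ | $(1,0)$ | $1$ | $2$ | $\sqrt5$ |
| $(\frac16,\frac13)$ | $(2,-1)$ | $\sqrt5$ | $\sqrt8$ | $3$ |
| $(\frac14,\frac14)$ | $(1,-1)$ | $\sqrt2$ | $\sqrt8$ | $\sqrt{10}$ |

At each of them $m$ and $(2,2)$ form a basis, and (2.1) holds strictly. So the rays of $a$ and $b$ are joined.

*The general case.* Case 1 joins $b+ja$ to $b+(j+1)a$ for all $j\ge0$. Case 2 joins $b+ja$ to $a$ for some $j=K^{o(1)}$.

Finally, list in angular order the primitive vectors of $\mathcal L_P$ in a disc of radius $K^{1+o(1)}\ge2LR$ that contains the two vectors we wish to join. Consecutive vectors form a basis whose sum lies outside the disc, so they are a pair $(a,b)$ as above. ∎

### 2.2 Nondegeneracy of the torsion

For a link put
$$\sigma=\frac{B(k,m)}{B(m,m)},\qquad \mu=\frac{B(k,k)}{B(m,m)}-\sigma^2 .$$

**Lemma 2.2.** *Almost surely $B|_{\omega^\perp}$ is nondegenerate and, for all small $s$, every vector $k$ of the chain has $|B(k,k)|=K^{2+o(1)}$. Moreover, at every link $|\sigma|$, $|\mu|$, $|\mu+\sigma^2|$ and $\operatorname{dist}(2\sigma,\mathbb Z)$ lie between $K^{-o(1)}$ and $K^{o(1)}$.*

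*Proof.* The chain depends only on $\omega$, and $B$ has a bounded density. Each of the $K^{o(1)}$ quantities $|B(k,k)|/|k|^2$ and $\operatorname{dist}(2\sigma,\mathbb Z)$ is below $\epsilon$ with probability at most $K^{o(1)}\epsilon$. Apply the Borel–Cantelli lemma. The remaining bounds follow, since $\mu B(m,m)^2$ is the determinant of $B$ in the basis $(m,k)$. ∎

Fix a large absolute constant $N$. From now on we condition on the coefficients with $|\alpha|<N$ and assume that Lemma 2.2 holds for them.

## 3 Normal forms and cylinders along the edges

### 3.1 Cylinders

We use an angle as time on the level $\{H=0\}$. In each chart the flow is then generated by a time-periodic Hamiltonian $\mathcal H(t,\psi,p,\varphi,J)$ with angles $\psi,\varphi$. Let $f$ be its period map. "Stable" and "unstable" always refer to the original direction of time.

A *cylinder* is a compact $f$-invariant $C^\ell$ annulus $\Lambda$, a graph over $(\varphi,J)$, with the following properties.

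- **(C1)** It lies inside a locally invariant normally hyperbolic annulus with one-dimensional strong leaves. An iterate of $f|_\Lambda$ is an area-preserving twist map, and $\partial\Lambda$ consists of KAM curves.
- **(C2)** One branch of $W^u(\Lambda)$ and one of $W^s(\Lambda)$ cut a section $\Pi=\{\psi=\psi_0\}$, transverse to the flow, in graphs $p=p^{u,s}(t,\varphi,J)$. Each strong leaf in these branches cuts $\Pi$ once.
- **(C3)** For every invariant Lipschitz graph $\Gamma\subset\Lambda$, the leaves through the orbits of $\Gamma$ cut $\Pi$ in Lipschitz graphs $L^{u,s}$ over $(t,\varphi)$.

**Lemma 3.1.** *Let $\mathcal G(t,\psi,p,J)$ have period at most $2\pi$ in $t$. Suppose that for $|J-J_0|\le1/M$ it has a hyperbolic periodic orbit whose exponent, splitting angle and twist are at least $1/M$. Here the twist is the absolute value of the $J$-derivative of the mean of $\dot\varphi$. Suppose that two separatrix branches cut $\Pi$ in graphs over $t$, with angles at least $1/M$. Suppose that the times to reach $\Pi$, and the space derivatives of $\mathcal G$ and of its flow along these branches, are bounded by $M$ up to order $2\ell$, apart from a term linear in $J$.*

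*If the space derivatives of $R$ up to order $2\ell$ are at most $\epsilon\le M^{-C}$, then $\mathcal G+R$ has a cylinder of height $M^{-C_1}$ centered at $J_0$. Its KAM curves fill all but $M^{C}\epsilon^{c}$ of its area. The constants $C$, $C_1$, $c$ depend only on $\ell$.*

*Proof.* Remove the linear term by a rotating frame and take Floquet coordinates. Rescale $J-J_0$ and the normal variables by powers of $M$. The system becomes a small perturbation of the product of a linear saddle with the identity. By A.1 the invariant annulus and its strong leaves persist, and they move by $M^{O(1)}\epsilon$. This gives (C2).

Apply A.3 to an iterate $f^j$ taking a time between $1$ and $1+2\pi$. Each resulting curve is minimal for $f^j$ and meets its $f$-image by exactness. So it is $f$-invariant. This gives (C1).

The derivative of an iterate taking time $M^{C_2}$ is within distance $1$ of a shear of size at least $M^{C_2-1}$. This iterate and its inverse preserve the orientation of $\Gamma$, so $\Gamma$ has slope $O(M^{1-C_2})$. The strong leaves carry $\Lambda$ to $\Pi$ by a map close to a shear of size $M^{O(1)}$. Taking $C_2$ large gives (C3). ∎

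### 3.2 Normal forms

Birkhoff normalization removes the dependence on $\theta$ below order $N$ in $I$. It uses only the coefficients that we have fixed.

Put $\eta=K^{-c}$, with $c=c(N)$ small. By (1.2), the generating functions are bounded by a power of $1/\eta$ on $|\operatorname{Im}\theta|\le1-\eta$. So for $|I|\le Cs$ the transformation moves $\theta$ by $s^{0.9}$ and $I$ by $s^{1.9}$ at most, and the remainder is at most $s^{N/2}$. By Lemma 2.2 the frequency direction is a coordinate on the zero level of the integrable part.

We use two kinds of chart.

- An *edge chart* is the $K^{-15}$-neighborhood of an arc of the chain, shortened by $K^{-11}$ at the ends of the edge. Put $\mathcal L=\mathbb Zk$ and $K'=|k|+\Delta$.
- A *link chart* is the ball of radius $K^{-10}$ about a link. Put $\mathcal L=\mathcal L_Q$ and $K'=K^4$.

In either chart, the divisors of the vectors $n\notin\mathcal L$ with $|n|\le K'$ are at least $K^{-13}$.

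**Lemma 3.2.** *In each chart there is an exact symplectic map $\Psi$, the Birkhoff transformation composed with a map $s^{N/4}$-close to the identity, such that*
$$H\circ\Psi=h(I)+\sum_{n\ne0}f_n(I)e^{in\cdot\theta},\qquad |f_n|\le e^{-(1-3\eta)|n|},$$
*and $|f_n|\le e^{-K'}$ if $n\notin\mathcal L$ and $|n|\le K'$. The Hessian of $h$ is $B+O(s)$.*

*Proof.* Remove the harmonics $n\notin\mathcal L$, $|n|\le K'$, by $\lceil K'\rceil$ Lie transforms. At each step give up a fraction of order $1/K'$ of $\eta$ and of the width of the chart. A step multiplies the size of these harmonics by at most $K^{C}s^{N/2}<1/e$, with $C$ absolute. The whole perturbation stays below $2s^{N/2}$ on $|\operatorname{Im}\theta|\le1-2\eta$. Include its average in $h$. ∎

In particular $f_n\preceq e^{-|n|}$ when $|n|=K^{1+o(1)}$.

### 3.3 Lower bounds for resonant coefficients

**Lemma 3.3.** *Let $u$ range over an interval of length at most one. Let $\xi$ be uniform on a fixed cube of dimension at most $K^3$, and let $\mathsf a$ be tiny. Suppose that $A(u,\xi)\in\mathbb C$ extends holomorphically, with $A\preceq1$, to a $K^{-C}$-neighborhood in $u$ and to $|\xi|\le R_0$, where $R_0\succeq1/\mathsf a$. Suppose that on some real plane of parameters, the derivative $D_\xi A(u,0)$ has both singular values $\succeq\mathsf a$, for all $u$. Then, outside an event of probability $e^{-K^{0.9}}$, we have $A\succeq\mathsf a$ for all $u$.*

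*Proof.* Let $\Xi=e^{K^{1-c}}$, with $c\le0.1$, bound all the implicit factors. By Cauchy's estimates, $D_\xi A$ and $\partial_uD_\xi A$ are at most $\Xi^C\mathsf a$, and $D^2_\xi A$ is at most $\Xi^C\mathsf a^2$. By the Cauchy–Binet formula, $D_\xi A$ has a $2\times2$ minor of size at least $\Xi^{-C}\mathsf a^2$. Hence, for fixed $u$, the event $|A|\le3\epsilon\mathsf a$ has probability at most $\Xi^C\epsilon^2$.

If $|A(u,\xi)|\le\epsilon\mathsf a$, then $|A(u,0)|\le\Xi^C\mathsf a$. On each of $K^C$ subintervals, $A(\cdot,0)$ is within $e^{-K^2}$ of a polynomial of degree $K^2$. The real and imaginary parts of that polynomial have at most $K^2$ monotone pieces. So the relevant set of $u$ is covered by $\Xi^C/\epsilon$ intervals, on each of which $A(\cdot,\xi)$ varies by at most $\epsilon\mathsf a$. The total probability is at most $\Xi^C\epsilon$. Take for $\epsilon$ a large negative power of $\Xi$. ∎

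We now choose the parameters. Fix $n$ with $|n|=K^{1+o(1)}$, a point $I^0$ in the chart, and an index $i$ with $|I_i^0|\ge cs$. Let $\xi$ consist of the normalized random coefficients of
$$I_i^Ne^{in'\cdot\theta},\qquad |n'-n|\le K^{2/3}.$$
On the thin strip $|\operatorname{Im}\theta|\le\eta$ they contribute $O_*(e^{-|n|}|\xi|)$. The normal form, run on this strip, is holomorphic in $\xi$ as long as this contribution is below $s^{N/2}$.

The torus $\Psi(\cdot,I^0)$ is a graph over $\theta$. On it, the function $I_i^{-N}e^{in\cdot\theta'}$, where $\theta'$ is the new angle, equals $e^{in\cdot\theta}$ times a function bounded by $Cs^{-N}$ on $|\operatorname{Im}\theta|\le\frac12$. Truncate the latter function at order $K^{2/3}$ and multiply back by $I_i^N$. We obtain a combination $V$ of our monomials, of norm $\preceq e^{|n|}$, such that
$$V\circ\Psi=e^{in\cdot\theta}+O(e^{-K^{3/5}})\qquad\text{for }|I-I^0|\le K^Ce^{-K^{2/3}}. \tag{3.1}$$

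Adding $\operatorname{Re}(\zeta V)$ to $H$ changes the normal form, to first order, by $\operatorname{Re}(\zeta V)\circ\Psi+\{H\circ\Psi,\chi\}$ with $\chi\preceq|\zeta|$. The bracket has zero mean along closed orbits.

Take $n=k$ at a point of $\ell_k$. The bracket with $h$ has no $k$-th harmonic there, and the rest of the bracket is tiny. So $f_k$ varies by $\frac\zeta2+o(|\zeta|)$. Apply Lemma 3.3, with $\mathsf a=e^{-|k|}$, on intervals of length $e^{-K^{2/3}}$. Outside an event of probability $O(1/K)$ we get
$$f_k\succeq e^{-|k|}\ \text{ along every arc},\qquad f_m\succeq e^{-|m|}\ \text{ at every link}. \tag{3.2}$$

### 3.4 Cylinders along an edge

Complete $k$ to a basis of $\mathbb Z^3$ of polynomial size. Put $\psi=k\cdot\theta$ and use a rotating basis angle as time. Near a point of the arc, rescale actions and time by the amplitude $|f_k|^{1/2}$ and polynomial factors. By Lemma 3.2 and (3.2), after a shift of $\psi$ the Hamiltonian becomes
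$$\tfrac12(p+\sigma'J)^2+\cos\psi+\Omega'J+\tfrac12\mu'J^2+\text{tiny}.$$
By Lemma 2.2, $|\sigma'|$ and $|\mu'|^{\pm1}$ are at most $K^C$. Lemma 3.1 applies with $M=K^C$ and covers the arc by cylinders. By local maximality, neighboring cylinders share a subannulus.

Cylinders from different charts also match. Suppose that two charts exhibit the flow near the same point of an edge as a small perturbation of a pendulum, with exponents $\lambda_1\ge\lambda_2$ in the original time.

Along a cylinder of the first chart, $k\cdot\theta$ stays in an arc of length $o(1)$. The same is then true in the second chart. So these orbits stay near one of the two equilibria of the second pendulum. Near the elliptic one all exponents are $o(\lambda_2)$, so it must be the hyperbolic one. By local maximality, a subannulus of the first cylinder lies in a cylinder of the second chart.

## 4 The separatrix map near a link

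### 4.1 The slow system

Fix a link $(m,k)$. Complete it to a basis by a vector $k'$ of norm at most $K^{1+o(1)}$. Put $x_1=m\cdot\theta$ and $x_2=k\cdot\theta$, and use $k'\cdot\theta$ as time. Center the actions at the link and rescale using (3.2).

The Hamiltonian becomes $\mathcal E(x,p)+R(x,p,\tau)$. Here $R$ is negligible and is periodic in the slow time $\tau$, with a tiny period $\varpi$ proportional to $|f_m|^{1/2}$. Write $\mathcal E=\mathcal E_0+\mathcal E_1$, where $\mathcal E_0$ is the average in $x_2$. Then
$$\mathcal E_0=\tfrac12(p_1+\sigma p_2)^2+\tfrac\mu2p_2^2+\cos x_1-1+\dots$$
The omitted terms are tiny for $|p|\le K^2$, and have relative size $O(K^{-5})$ in the rest of the chart. The constants $\sigma,\mu$ differ from those of Lemma 2.2 by $O(K^{-2})$.

Put
$$\delta=e^{|m|-N_0},\qquad\delta_1=e^{|m|-N_1},\qquad\delta_2=e^{|m|-|k|}.$$
We have $\mathcal E_1\preceq\delta$. For $|q|\ge2$ we have $|qk+jm|\ge|q|(N_0-|m|/2)$, so the harmonics of $\mathcal E_1$ of order at least two in $x_2$ add up to $O_*(\delta^2)$. By (2.1),
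$$\delta,\qquad\delta^{3/2}/\delta_1,\qquad\delta^2/\delta_2\qquad\text{are tiny}. \tag{4.1}$$

The saddles of $\mathcal E_0$ give the *strong cylinders*, as in Section 3.4. These match the cylinders of the edge of $m$. A symplectic shift puts the saddles at $x_1=0$. Let $e(p_2)$ be their energy, and put $\Omega=e'(p_2)$ and $w=\mathcal E_0-e(p_2)$.

The two edges of $k$ correspond to rotations in the two directions. We treat $\dot x_1>0$ and write $p$ for $p_2$. For $w>K$ the rotation is uniform up to $O(1/w)$, and we define $w$ from the period as for the pendulum.

On the level $\mathcal E_0=E$, one rotation takes a time $T$ and advances $x_2$ by
$$\Theta(p,E)=\Omega T+2\pi\sigma+\dots,$$
with errors of the size indicated above. The resonance $k$ is the curve $\Theta=0$. We parametrize it as $(p(w),E(w))$. On it, up to the same errors,
$$\Theta_p=T\,(\mu+\sigma^2\Phi(w)),\qquad \Phi=-4\pi^2T_w/T^3=M_3/M_1^3,$$
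where $M_j$ is the mean of $(w+1-\cos x)^{-j/2}$ over the circle.

By the Cauchy–Schwarz inequality, $\Phi'=\frac32(M_3^2-M_1M_5)/M_1^4<0$. Also $\Phi\asymp1/(w|\log w|^3)$ as $w\to0$, and $\Phi-1\asymp w^{-2}$ as $w\to\infty$, with the corresponding derivatives.

Hence $\Theta_p$ has no zero if $\mu+\sigma^2>0$. Otherwise it has exactly one, the *fold* $w_f=K^{o(1)}$. The fold is simple, and $|\Theta_{pp}|$ and $|\Theta_E|$ are $K^{o(1)}$ there. For $w\le1$, away from the fold, $|\Theta_p|\succeq1/w$.

### 4.2 Formulas for the separatrix map

Take the section $x_1=0$ in the level $\mathcal E=E$. Let $\psi$ be the value that $x_2$ reaches at $x_1=\pi$ along the unperturbed orbit. The coordinates $(\psi,p)$ are canonical.

**Lemma 4.1.** *Near the resonance, and after a change of variables of size $O_*(\delta)$, the return map is*
$$p^+=p+\partial_\psi\operatorname{Re}(Ae^{i\psi})+O_*(\delta^2/\sqrt w),\qquad \psi^+=\psi+\Theta(p^+,E)+O_*(\delta/\sqrt w). \tag{4.2}$$
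*Here $w\ge\delta^{1.1}$ is the smaller of the initial and final values. The amplitude $A(p,E)$ satisfies $A\preceq\delta T$ and $A_p\preceq\delta/\sqrt w$. On the resonance, $\operatorname{Re}(Ae^{i\psi})$ is the first harmonic of $-\int\mathcal E_1\,d\tau$ along the unperturbed closed orbit. A fixed point has return time $T+O_*(\delta/\sqrt w)$. These bounds persist under complex variations of $\psi$, $\log w$ and $p/\max(1,\sqrt w)$ of size $K^{-C}$.*

*Proof.* Put $d=(w+\sin^2(x_1/2))^{1/2}$, so that $\dot x_1\asymp d$.

For $w\le K$ we have $|\Omega|\ge K^{-2}$. Solve $\Omega\,\partial_{x_2}\chi=\mathcal E_1|_{\text{saddles}}$ and apply the time-one map of $\chi$. Afterwards $\mathcal E_1\preceq\delta d+\delta^2$. Integrals of the first-order term along closed orbits are unchanged.

Use $x_1$ as time. Then $dp/dx_1\preceq\delta$. On the first half of the rotation compare with the unperturbed orbit having the initial value of $p$. On the second half compare with the one having the final value. The deviation of $p$ is $O_*(\delta d)$, which is much smaller than $d^2$.

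The rates $dx_2/dx_1$ and $d\tau/dx_1$ have $p$-derivatives $O_*(d^{-3})$. The perturbation changes them directly by $O_*(\delta d^{-2})$. So the errors in $x_2$ and $\tau$ are
$$O_*\Big(\delta\int d^{-2}dx_1\Big)=O_*(\delta/\sqrt w).$$
Substituting this in the equation for $p$ gives the error $O_*(\delta^2/\sqrt w)$, which also absorbs the higher harmonics. Differentiating the integral gives the bound for $A_p$.

For $w>K$ no preliminary change is needed. All perturbing terms are $O_*(\delta/\sqrt w)$, and the same comparison applies. ∎

### 4.3 Computation of the amplitude

**Lemma 4.2.** *Outside an event of probability $O(1/K)$, along the resonance at every link,*
$$\frac{|A|}T\succeq\begin{cases}\delta,&\delta^{1.1}\le w\le e^{-K^{1/4}},\\ \delta_1,&e^{-K^{1/4}}\le w\le K,\\ \delta_2,&w\ge K.\end{cases}$$

*Proof.* Let $x(t)$, $|t|\le T/2$, be the rotation of the pendulum with $x(0)=\pi$. The harmonic $k+jm$ enters $A/T$ with the factor
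$$a_j=\frac1T\int e^{i(\sigma+j)(x(t)-\pi)+i\Omega t}\,dt,\qquad \Omega=-2\pi\sigma/T,$$
up to sign. Let $j_0$ and $j_1=j_0\pm1$ realize $N_0$ and $N_1$. They are at most $K^{o(1)}$ in absolute value.

In the first range, $x$ is near $0$ or $2\pi$ for all but a short time. This gives
$$|a_{j_0}|=\Big|\frac{\sin\pi\sigma}{\pi\sigma}\Big|+O(K^{o(1)}/T)\ge K^{-o(1)}.$$
In the third range, $a_0=1+o(1)$.

In the second range, differentiate $e^{iq(x-\pi)}$ twice, with $q=\sigma+j$, and integrate by parts. This gives
$$\big(\Omega^2-2q^2(w+1)\big)a_j=q(q+\tfrac12)a_{j+1}+q(q-\tfrac12)a_{j-1}.$$
By Lemma 2.2 the coefficients on the right are at least $K^{-o(1)}$ in absolute value. Therefore
$$|a_j|\le K^{C(|j-j_0|+1)}\max(|a_{j_0}|,|a_{j_1}|).$$
Now insert the weight $\sin^{2r}(x/2)$, $r=\lceil K^{1/3}\rceil$, in the integral for $a_0$. The weight is concentrated where the phase is $o(1)$, so the result is at least $K^{-C}$. The result is also a combination of the $a_j$ with $|j|\le r$, whose coefficients have total modulus one. Hence $\max(|a_{j_0}|,|a_{j_1}|)\ge e^{-K^{1/2}}$.

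Divide the range of $\log w$ into intervals of length $e^{-K^{2/3}}$. On each one choose $j$ as above, and use the parameters of Section 3.3 with $n=k+jm$.

The function $A/T$ is holomorphic and $\preceq1$ as long as their contribution is at most $K^{-C}|f_m|$. By (3.1), adding $|f_m|\operatorname{Re}(\zeta V)$ changes $A/T$ by a factor of polynomial size times $a_j\zeta+O(e^{-K^{3/5}}|\zeta|)$. Indeed, the Poisson bracket and the variation of the unperturbed orbit contribute tiny amounts. For very large $w$ the error is $o(|\zeta|)$ instead, which suffices there. Apply Lemma 3.3 with $\mathsf a=e^{|m|-|n|}$. ∎

### 4.4 Cylinders along the weak resonance

At a point $w_0$ of the resonance put
$$\rho=|A/\Theta_p|^{1/2},\qquad\kappa=|A|/\rho,\qquad p=p(w_0)\pm\rho y.$$
Shift $\psi$ by the argument of $A$, adding $\pi$ if necessary. Near the fold we only consider points where
$$\beta:=\rho|\Theta_{pp}/2\Theta_p|\le\tfrac13,$$
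so that $|\Theta_p|\succeq|A|^{1/3}$. Near the separatrix we stop just beyond the first point where $\vartheta:=|A/w_0|^{1/2}$ reaches $2$.

By (4.1) and Lemma 4.2, the quantities
$$\frac{\delta^2}{\sqrt{w_0}\,|A|}\qquad\text{and}\qquad\frac{\delta^2}{w_0|A\Theta_p|}$$
are tiny. So in the variables $(\psi,y)$ both errors in (4.2), and the variation of $A$, are tiny compared with $\kappa$. By Cauchy's estimates the same holds for their derivatives.

Up to $o(\kappa)$ in $C^{2\ell}$, and up to reversing both $\psi$ and $y$, the return map is therefore the time-$\kappa$ map of
$$G=g(y)+\cos\psi,\qquad g'(y)=\begin{cases}y+\beta y^2,&w_0\ge e^{-K^{1/4}},\\ \vartheta^{-1}\log(1+\vartheta y),&w_0\le e^{-K^{1/4}}.\end{cases} \tag{4.3}$$
In the second case we used $wT_w=-1+o(1)$. There $1+\vartheta y$ is $w/w_0$ up to a small error, and $\kappa=(1+o(1))|\Omega|\vartheta$. In both cases $\kappa\to0$.

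The functions $G$ form a compact family. Each has a saddle at the origin with a homoclinic loop in $y>0$ that crosses $\psi=\pi$ transversally. We suspend the return map by a time-periodic Hamiltonian $\kappa(G+o(1))$. With $x_1$ as time and $(\varphi,J)=(\tau,E)$, the hypotheses of Lemma 3.1 hold with moderate $M$, provided we verify the twist.

Let $T_*(w)$ be the period of the saddle orbit. By (4.2), its momentum differs from $p(w)$ by $O_*(\delta/(\sqrt w|\Theta_p|))$. So $T_*/T-1$ is $O_*(\delta/\sqrt w)$, $O_*(\delta/|\Theta_p|)$ and $O_*(\delta)$ in the three ranges of Lemma 4.2.

The saddle continues holomorphically as long as $A$ and $\Theta_p$ change by less than a tenth. In the three ranges this allows discs in $\log w$ of radius
$$\succeq1,\qquad \succeq\min(|A|/\delta,|\Theta_p|),\qquad \succeq\delta_2/\delta.$$
By (4.1) and Cauchy's estimate, $d(T_*/T)/d\log w$ is tiny. On the other hand $|d\log T/d\log w|\ge K^{-C}$. So $|dT_*/dE|$ has a moderate inverse, which is the required twist.

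Since $R$ is negligible, we obtain overlapping *weak cylinders* along the resonance. For large $w$ they match those of the edge chart, by Section 3.4. It remains to reach the separatrix and to cross the fold.

### 4.5 Connection with the strong cylinder

**Lemma 4.3.** *Consider the weak cylinder at $\vartheta=2$ and the strong cylinder at the same energy. In each direction there are points $x,x^+$ on their KAM curves such that the unstable leaf of $x$ meets the stable leaf of $x^+$, transversally to the stable manifold of the cylinder containing $x^+$.*

*Proof.* We first work in the slow system. Put $u=w/w_0$. Here $\kappa=K^{-1+o(1)}$, and for $u,u^+\ge\kappa^2$ formula (4.2) reads
$$u^+=u+2\kappa\sin\psi,\qquad\psi^+=\psi+\tfrac\kappa2(1+o(1))\log u^+ ,$$
up to errors that are tiny in $C^1$. The factor $1+o(1)$ is also valid for the derivative.

The lower unstable branch of $G$ reaches $u=0$ at the negative angle with $\cos\psi=\frac34$. The branch of the map follows it down to $u=\epsilon$, for any fixed $\epsilon>0$. After that, $u$ decreases by at least $\kappa$ per step. So $\psi$ changes by only $O(\epsilon|\log\epsilon|)+o(1)$ before $u$ reaches $\kappa^2$.

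Thus $\cos\psi>\frac12$ along the branch. The cone $\{d\psi>0,\ du>0\}$ is therefore preserved, and the branch is a monotone curve. Along it, the function $u+2\kappa\sin\psi$ decreases through zero, with derivative at least $c\kappa$ in absolute value.

By the Poincaré–Melnikov formula, the stable manifold of the strong periodic orbit is the zero set of this function, up to a tiny $C^1$ error. This is the calculation of Lemma 4.1 with $w^+=0$. So the two manifolds cross with moderately bounded inverse angle. The inverse map gives the other direction in the same way.

The crossing persists in the full system. It defines an area-preserving map $x\mapsto x^+$ on a disc whose inverse area is moderate. Near this energy $\Omega\ne0$, and the period of the strong orbit is monotone in $E$. So on both cylinders the dynamics is a negligible perturbation of an integrable twist map. By A.3 the complements of the KAM curves have negligible area. Hence some $x$ and its image both lie on KAM curves. ∎

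### 4.6 Crossing the fold

Near the fold, the function $G$ has a second saddle at $(\pi,-1/\beta)$. It belongs to the part of the resonance beyond the fold. The two saddle values are $1$ and $1/(6\beta^2)-1$. They agree at $\beta^2=1/12$, which is within our range $\beta\le\frac13$.

At this value the separatrices reconnect. Each saddle has a branch going to the other, and these branches cross $\psi=\pm\pi/2$ transversally. By Lemma 3.1, properties (C2) and (C3) hold for them too.

The *periods* of a KAM curve are the integrals of the Liouville form over the two basic cycles of its suspension.

**Lemma 4.4.** *Outside a further event of probability $O(1/K)$, at every fold the two cylinders contain KAM curves with the same periods.*

*Proof.* In the slow system the periods are given by $E$ and the action $S_i(E)$ of the $i$-th saddle orbit. The difference $S_1-S_2$ vanishes at some $E_*$ with $\beta^2=1/12+o(1)$. Its derivative is $\pm(T_{*,1}-T_{*,2})$, which has a moderate inverse. The rotation numbers at $E_*$ are
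$$\varrho_i=T(w_f)(1+O_*(\rho))/\varpi,\qquad\rho\preceq|A|^{1/3}.$$

Use the parameters of Section 3.3 with $n=m$. For one real coordinate $\xi$ we have $\partial_\xi\log|f_m|\succeq1$, and so $\partial_\xi\log\varpi\succeq1$. The derivative of $\log T(w_f)$ is tiny.

The term $O_*(\rho)$ is holomorphic on a $\xi$-disc of radius $\succeq|A|/\delta$. Its derivative is therefore $O_*(\delta|A|^{-2/3})$, which is tiny by (4.1). Hence $\partial_\xi\varrho_i$ has a moderate inverse.

In the full system, A.3 extends the periods of the KAM curves to $C^1$ functions of the rotation number and of $\xi$. These differ negligibly from the functions above. Equating them and using the implicit function theorem gives $\tilde\varrho_1(\xi)$ and $\tilde\varrho_2(\xi)$, negligibly $C^1$-close to $\varrho_1$ and $\varrho_2$.

Both numbers are Diophantine in the sense of A.3, except for a set of $\xi$ of negligible measure. Cover the range of $\xi$ by moderately many intervals, and sum over the coordinates and the links. ∎

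We now apply the Borel–Cantelli lemma over the scales.

**Proposition 4.5.** *Almost surely the level $\{H=0\}$ contains a sequence of cylinders converging to $\mathcal T$, in which any two neighbors satisfy one of the following.*

- **(R1)** *They share a subannulus.*
- **(R2)** *They are connected in both directions as in Lemma 4.3.*
- **(R3)** *They lie in one chart, their manifolds meet sections as in (C2) and (C3) in both directions, and they contain KAM curves with the same periods.*

## 5 Drift along the cylinders

### 5.1 Transitions and almost sure conditions

For $x\in\Lambda$ let $W^u(x)$ be the union of the strong unstable leaves along the orbit of $x$. Define $W^s(x)$ in the same way.

Let $\Lambda'=\Lambda$, or let $\Lambda'$ be a neighbor of type (R3). For $t\in\mathbb R$ let $Z(x,t)$ be the point of $\Pi$ on the strong unstable leaf of the time-$t$ image of $x$. Put
$$z(x,t)=(p-p^s)(Z(x,t)).$$
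Project $Z(x,t)$ along $p$ to the stable manifold. Let $x^+(x,t)$ be the point at time $0$ whose orbit is asymptotic to the orbit of this projection. Thus $z=0$ means $Z(x,t)\in W^s(x^+)$.

**Lemma 5.1.** *Almost surely the following hold for all our cylinders, at zeros with $x\in\Lambda$ and $x^+\in\Lambda'$.*

- **(G1)** *$dz\ne0$.*
- **(G2)** *One of $z_t,z_{tt},z_{ttt}$ is nonzero.*
- **(G3)** *Let $\Lambda'=\Lambda$, and let $(x,t)$ and $(x,t')$, $t\ne t'$, be zeros with the same $x^+$, where $x$ and $x^+$ are not periodic. Consider the loop in $\Pi$ that goes from $Z(x,t)$ to $Z(x,t')$ along $W^u(x)$ and returns along $W^s(x^+)$. The integral of the Liouville form over this loop is nonzero.*

*In addition:*

- **(G4)** *Periodic orbits in $\{H=0\}$ have no nontrivial multiplier equal to $1$, and the invariant manifolds of hyperbolic ones are transverse in the level.*

*Proof.* Cylinders and sections persist on open subsets of the cube of coefficients, with its product topology. So each condition says that $0$ is a regular value of countably many maps, defined on finite-dimensional manifolds and depending on $F$. In (G2) there are four equations and three unknowns. In (G3) there are five equations and four unknowns. In these two cases regularity means that there are no solutions.

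We claim that at each solution the derivative with respect to smooth perturbations of $H$ is onto. For (G4) this is the standard flow-box argument [Ro].

For the other conditions, perturb $H$ in a small flow box just before $Z(x,t)$, or just before $Z(x,t')$ in (G3). This leaves the cylinders and the stable hypersurface in $\Pi$ unchanged. It moves the unstable hypersurface by the Hamiltonian field of an arbitrary function $\chi$ on $\Pi$ supported near that point. So the jet of $z$ varies arbitrarily, which gives (G1) and (G2). In (G3), the differential of $\chi$ at the point moves $z$ and $x^+$ arbitrarily. If this differential vanishes, the integral changes by $\pm\chi(Z(x,t'))$. This proves the claim.

The monomials in (1.1) span a dense subspace of $C^{2\ell}$ on compact sets away from $I=0$. So finitely many coefficients already give surjectivity, near the solution and near $F$. By Sard's theorem and Fubini's theorem, the exceptional set in such a neighborhood is null. Countably many neighborhoods suffice. ∎

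From now on we fix $F$ satisfying Proposition 4.5 and Lemma 5.1. Let $\mathcal W\subset\{H=0\}$ be a compact forward-invariant set. For a cylinder $\Lambda$ let $\mathcal A(\Lambda)$ be the closure of the interior of
$$\{x\in\Lambda:W^u(x)\subset\mathcal W\}.$$
This set is $f$-invariant. If it meets a KAM curve, it contains that curve. Write $\mathcal A=\mathcal A(\Lambda)$ and $\mathcal A'=\mathcal A(\Lambda')$.

**Lemma 5.2.**

*(a) Let $x\in\mathcal A$. If $W^u(x)$ meets $W^s(\Lambda')$ transversally at a point of $W^s(x^+)$, with $x^+\in\operatorname{int}\Lambda'$, then $x^+\in\mathcal A'$.*

*(b) Near a zero of $z$ with $x\in\mathcal A$ and $x^+\in\operatorname{int}\Lambda'\setminus\mathcal A'$, the function $z$ takes exactly one of the two signs on $\mathcal A\times\mathbb R$.*

*Proof.* (a) By transversality and A.1, the correspondence $x\mapsto x^+$ is a local area-preserving diffeomorphism. It maps the interior of $\mathcal A$ near $x$ onto an open set with $x^+$ in its closure. By A.2, the unstable manifold of every recurrent point of this open set lies in $\mathcal W$. Recurrent points are dense and $\mathcal W$ is closed.

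(b) By (G2) there is a nearby $t_1$ with $z(x,t_1)\ne0$, say positive. Then $z(x',t_1)>0$ for $x'$ near $x$. Suppose that $z(x',t')<0$ at a nearby point with $x'\in\mathcal A$. By (G1) and Sard's theorem, we can move $x'$ within $\mathcal A$ so that the nearby zeros of $z(x',\cdot)$ are simple. One of them lies between $t'$ and $t_1$. By (a) it lands in $\mathcal A'$, a contradiction. ∎

We call the sign in (b) the *local sign* of the zero. It is locally constant on the set of such zeros.

### 5.2 Crossing a cylinder

**Proposition 5.3.** *If $\mathcal A(\Lambda)$ contains one KAM curve, then it contains all KAM curves of $\Lambda$.*

*Proof.* Let $\Gamma_0\subset\mathcal A$ be a KAM curve. Add to $\mathcal A$ the region below $\Gamma_0$, and let $\mathcal C$ be the connected component containing that region. We show that $\mathcal C$ meets the upper boundary. Then $\mathcal A$ meets every KAM curve above $\Gamma_0$. The argument below $\Gamma_0$ is the same.

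Suppose that $\mathcal C$ misses the upper boundary.

*Step 1: a barrier.* By A.4, the frontier of the upper component of $\Lambda\setminus\mathcal C$ is an invariant Lipschitz graph $\Gamma\subset\mathcal A$. The closed region $\mathcal C_\Gamma$ below $\Gamma$ is a connected component of $\mathcal A\cup\mathcal C_\Gamma$. So it has arbitrarily small neighborhoods that are open and closed in $\mathcal A\cup\mathcal C_\Gamma$.

Let $v_0$ be the height above $\Gamma$. Subtract from $v_0$ a small multiple of a cutoff that equals $1$ on such a neighborhood and $0$ on the rest of $\mathcal A$. We obtain continuous functions $v$, arbitrarily close to $v_0$, whose zeros lie in $\operatorname{int}\Lambda\setminus\mathcal A$.

*Step 2: the rotation number of $\Gamma$ is irrational.* Otherwise, by (G4), $\Gamma$ contains finitely many periodic points. An invariant oriented Lipschitz curve through such a point forces a positive eigenvalue. So these points are hyperbolic. The arcs between them consist of heteroclinic or homoclinic points, contrary to (G4).

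*Step 3: the splitting function.* The graphs $L^u$ and $L^s$ are Lagrangian, since they are foliated by characteristics. By A.1 they have the same periods. So the difference of the restrictions of $J\,d\varphi-\mathcal H\,dt$ to them is $dS$, for a $C^{1,1}$ function $S$ on the torus with coordinates $(t,\varphi)$. Its critical points are the intersections of $L^u$ and $L^s$. By (G2), $S$ is not constant.

We claim that no regular level curve of $S$ is contractible. Suppose that one bounds a disc $D$. Lift $D$ to the plane, so that $z$ and $x^+$ become functions on $D$ through the points of $L^u$.

The function $v_0(x^+)$ has the sign of $S_\varphi$. Where $S_\varphi=0$, the function $z$ has the sign of $S_t$, up to a fixed sign, because $\mathcal H_p\ne0$ on $\Pi$. Hence $(z,v_0(x^+))$ has degree $\pm1$ on $\partial D$, as $\nabla S$ does. The same holds for $(z,v(x^+))$ if $v$ is close to $v_0$.

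By Lemma 5.2(b), the zeros of the latter map split into two disjoint compact sets according to their local sign. Add a small positive bump to $z$ near the first set and a small negative bump near the second. This removes all zeros without changing the degree, a contradiction.

By A.5 there are regular values increasing to $\max S$. The components of the corresponding superlevel sets that contain a fixed maximum point are nested essential annuli. They have a common primitive homology class $h$. Lift them to a strip $\Sigma$ in the plane, and complete $h$ to a basis $(h,h')$ of the deck group. Then $\Sigma\cap h'\Sigma=\emptyset$.

*Step 4: two homoclinic orbits with the same ends.* A point $q$ of the plane determines a point of $L^u$ and a point of $L^s$. These determine points $a(q)$ and $b(q)$ of the lifted curve $\tilde\Gamma\cong\mathbb R$, on whose unstable and stable manifolds they lie.

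The deck group acts on $a$ and $b$ in the same way, through the unit translation and the lift of $f^{-1}$. By Step 2 we can choose a coordinate on $\tilde\Gamma$ in which $h$ acts as a unit translation. Then $h'$ acts as the lift of a circle homeomorphism with irrational rotation number.

Let $\gamma$ be a lifted boundary curve of one of our annuli, and put $X=(a,b)(\gamma)\subset\mathbb R^2$. We claim that $X$ meets $(h'\times h')X$.

Let $X_-$ be the complement of the upper component of $\mathbb R^2\setminus X$. The function $b-a$ is bounded above on $X_-$. If the claim fails, then $(h'\times h')X_-\subset\operatorname{int}X_-$, after replacing $h'$ by its inverse if necessary. By periodicity, $h'\times(h'+\epsilon)$ maps $X_-$ into itself for some $\epsilon>0$. But $h'+\epsilon$ has a strictly larger rotation number than $h'$, by A.6. So $b-a$ tends to $+\infty$ along orbits, a contradiction.

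Now let the level tend to $\max S$. Modulo $h$, the pairs of points found above stay in a compact set, because $a$ is proper on $\Sigma$. In the limit we get distinct points $q_1\in\Sigma$ and $q_2\in h'\Sigma$ with
$$S(q_1)=S(q_2)=\max S,\qquad a(q_1)=a(q_2),\qquad b(q_1)=b(q_2).$$
They give two zeros of $z$ with the same $x$ and the same $x^+$. Their times differ, since $(a,t)$ are coordinates on the plane. The integral in (G3) equals $S(q_2)-S(q_1)=0$. This contradicts (G3). ∎

### 5.3 Passing to the next cylinder

Say that $\Lambda$ is *reached* if $\mathcal A(\Lambda)$ contains its KAM curves.

**Lemma 5.4.** *If a cylinder of Proposition 4.5 is reached, then so are its neighbors.*

*Proof.* By Proposition 5.3 it suffices to find one KAM curve in $\mathcal A'$. In case (R1) take one inside the common subannulus. In case (R2) use Lemma 5.2(a).

In case (R3), let $\Gamma\subset\mathcal A$ and $\Gamma'\subset\Lambda'$ be the KAM curves with equal periods. Suppose that $\Gamma'\cap\mathcal A'=\emptyset$. The graphs $L^u(\Gamma)$ and $L^s(\Gamma')$ differ by $dS$ for a $C^2$ function $S$ on the torus.

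The stable hypersurface in $\Pi$ is a graph, so the mean value theorem shows that $z$ has the sign of $\pm Y\cdot\nabla S$, with a fixed sign. Here $Y$ is a $C^1$ vector field with $t$-component $1$. At critical points of $S$ it equals the characteristic field of $L^s(\Gamma')$, whose flow is minimal.

Take a maximum point of $S$, and the maximal segment of its $Y$-orbit that stays in the maximum set. If this segment contains a half-orbit, then $S$ is constant by minimality, contrary to (G2).

So the segment is compact. It consists of zeros of $z$ with $x\in\Gamma$ and $x^+\in\Gamma'$. The function $Y\cdot\nabla S$ takes positive values arbitrarily close to its beginning and negative values arbitrarily close to its end. But the local sign is constant along the segment, by Lemma 5.2(b). This is a contradiction. ∎

### 5.4 Proof of Theorem 1.1

Let $\Lambda_1,\Lambda_2,\dots$ be the cylinders of Proposition 4.5. Choose $r>0$ so small that $\Lambda_1$ lies outside $\{|I|\le r\}$.

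Suppose that the forward orbit of some neighborhood of $\mathcal T$ in $\{H=0\}$ stays in $\{|I|\le r\}$. Let $\mathcal W$ be its closure. For large $j$ the set $\mathcal W$ contains a neighborhood of $\Lambda_j$ in the level. So it contains $W^u(\Lambda_j)$, and $\Lambda_j$ is reached.

By Lemma 5.4, applied finitely many times, $\Lambda_1$ is reached. Then $\mathcal W$ meets $\Lambda_1$, a contradiction. Hence every neighborhood of $\mathcal T$ in $\{H=0\}$ contains a point whose forward orbit leaves $\{|I|\le r\}$. ∎

## Appendix A. Classical results used in the proof

**A.1 Normal hyperbolicity** [HPS, DLS]. Suppose that the normal rates of a locally invariant manifold dominate the $r$-th powers of its tangential rates. Then the manifold, its stable and unstable manifolds, and their strong foliations persist under $C^r$-small perturbations. They are $C^{r-1}$, jointly with parameters. The manifold contains all orbits that stay in a fixed neighborhood of it. For exact symplectic systems, projection along the strong leaves pulls the symplectic form back to the symplectic form, and it preserves integrals of the Liouville form over loops.

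**A.2 Inclination lemma** [Sa, GLS]. Let $\Lambda$ be as in (C1), and let $x\in\Lambda$ be recurrent. If an arc meets $W^s(\Lambda)$ transversally at a point of $W^s(x)$, then the closure of its forward orbit contains $W^u(x)$.

**A.3 KAM theorem** [Pö, BHT]. Let an exact area-preserving map be $\epsilon$-close in $C^\ell$, jointly with a parameter, to $(\varphi+\varrho(J),J)$. Suppose that $|\varrho'|\ge1/M$, that the derivatives of $\varrho$ are at most $M$, and that $\epsilon\le M^{-C}$. There is $c>0$ such that each rotation number in the interior of the range satisfying
$$\operatorname{dist}(q\varrho,\mathbb Z)\ge\epsilon^cq^{-2}\qquad\text{for all }q\ge1$$
is realized by a $C^3$ invariant graph with minimal dynamics. We call these graphs KAM curves. They fill all but $M^C\epsilon^c$ of the area. They extend to a family that is $C^1$ in the rotation number and the parameter, and is $M^C\epsilon^c$-close to the unperturbed family.

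**A.4 Birkhoff's theorem** [Ma, He]. Let an area-preserving monotone twist map leave invariant an open annulus that contains a neighborhood of one end and misses a neighborhood of the other. Then the frontier of this annulus is a Lipschitz graph.

**A.5 Sard's theorem** [Ba]. The critical values of a $C^{1,1}$ function on a surface have measure zero.

**A.6 Rotation numbers** [KH]. If $g$ lifts a circle homeomorphism with irrational rotation number, then $g+\epsilon$ has a strictly larger rotation number for every $\epsilon>0$.
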